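\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}\newtheorem{Rem}[Thm]{Remark}
\def\C{\mathbb C}\def\R{\mathbb R}\def\PP{\mathbb P}\def\HH{\mathbb H}
\def\D{\mathcal D}\def\V{\mathcal V}\def\eps{\varepsilon}
\def\vol{\operatorname{vol}}\def\Im{\operatorname{Im}}
\def\Aut{\operatorname{Aut}}\def\Sym{\operatorname{Sym}}

\begin{document}
\title[Proper holomorphic maps]{Proper holomorphic maps between bounded symmetric domains with arbitrary rank differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be an irreducible bounded symmetric domain of rank $r\ge2$. We study proper holomorphic maps $f\colon\Omega\to\Omega'$ with no restriction on the rank of $\Omega'$ and no boundary regularity. For $\Omega'=D^I_{p,q}$, $q\le p$, we prove that properness is an algebraic condition: $f$ is proper if and only if it satisfies a linear interpolation identity whose data are isotropic on the boundary and have degree at most $(q-1)/(r-1)$. The map induced by $f$ on maximal boundary components is rational, and its multiplicity $m$ and degree $d$ satisfy $m+(r-1)d\le q$. This is sharp for all $r$ and $1\le m\le d$. The map $f$ is rational up to a meromorphic block with at most $q-m-(r-1)d$ columns. For an arbitrary bounded symmetric domain $\Omega'$, we deduce that a holomorphic map with boundary values in $\partial\Omega'$ on a set of positive measure is proper, that the proper maps form a compact space modulo $\Aut(\Omega')$, and that their fibers have uniformly bounded cardinality.
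\end{abstract}
\maketitle

\section{Introduction}

This article treats proper holomorphic maps from an irreducible bounded symmetric domain $\Omega$ of rank $r\ge2$ into a bounded symmetric domain $\Omega'$ of any rank.

For unit balls, the theory depends on boundary regularity. Forstneri\v c \cite{F89} proved that sufficiently smooth proper maps $\mathbb B^n\to\mathbb B^N$, $n\ge2$, are rational of bounded degree, while there are proper maps without such smoothness \cite{F86}. For rational maps and $n\ge3$, D'Angelo proposed the estimate $1+(n-1)\deg f\le N$. See \cite{LP12} for monomial maps and \cite{HSY26} for a recent account.

In higher rank one expects the boundary components to take the place of regularity. Building on Mok--Tsai \cite{MT92}, Tsai \cite{Ts93} showed that $\operatorname{rank}\Omega'\ge r$, and that $f$ is totally geodesic when equality holds. After work of Kim--Zaitsev \cite{KZ15} and Chan \cite{C20}, Kim--Mok--Seo \cite{KMS23} proved that for $\operatorname{rank}\Omega'<2r-1$, and for several pairs of types, $f$ is the product of a standard embedding and an arbitrary holomorphic map. Seo's generalized Whitney maps \cite{S15} show that this fails in rank $2r-1$. For larger rank differences, Kim \cite{K23} split off a rational proper factor from maps between type~I domains which are $C^2$ near a Shilov boundary point and preserve the Shilov boundaries there. Gao \cite{G26} obtained gap theorems for maps which are holomorphic across the boundary and preserve the Shilov boundaries. Our aim is a structure theorem and a sharp degree estimate that need none of these hypotheses.

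We realize $\Omega$ as the unit ball of the spectral norm on a vector space $V$. Its maximal boundary components are parametrized by the compact manifold $M\subset V$ of minimal tripotents. This manifold is a real form of the moduli space $\D$ of characteristic subspaces $X_\mu$ of rank $r-1$. The boundary of a minimal disk gives a circle in $M$, which complexifies to a rational curve in $\D$. The \emph{degree} of a line bundle on $\D$ is its degree on this curve. Details are in Section~\ref{prelim}. We write $D^I_{p,q}$ for the domain of $p\times q$ matrices of operator norm less than one.

\begin{Def}
An \emph{isotropic section} of a line bundle $L$ on $\D$ is a nonzero pair $F=(a,b)\in H^0(\D,L)^q\oplus H^0(\D,L)^p$ with $|a|=|b|$ on $M$. A holomorphic map $f\colon\Omega\to D^I_{p,q}$ is \emph{subordinate} to $F$ if
\begin{equation}\label{sub}
f(z)\,a(\mu)=b(\mu)\qquad\text{for all }\mu\in\D,\ z\in X_\mu\cap\Omega .
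\end{equation}
\end{Def}

For example, if $\Omega=D^{III}_r$, then $a$ and $b$ are vectors of homogeneous polynomials on $\C^r\oplus\C^r$ with $|a(u,\bar u)|=|b(u,\bar u)|$, and \eqref{sub} reads $f(Z)\,a(u,Zu)=b(u,Zu)$.

\begin{Thm}\label{main}
Let $\Omega$ be an irreducible bounded symmetric domain of rank $r\ge2$, and let $f\colon\Omega\to D^I_{p,q}$, $q\le p$, be holomorphic. The following are equivalent.
\begin{enumerate}
\item $f$ is proper.
\item $\limsup_{t\uparrow1}\|f(te)\|=1$ for all $e$ in a subset of $M$ of positive measure.
\item $f$ is subordinate to an isotropic section of a line bundle of degree at most $(q-1)/(r-1)$.
\item There are $C,\kappa>0$ with $1-\|f(z)\|\le C(1-\|z\|)^\kappa$ on $\Omega$.
\end{enumerate}
\end{Thm}

The bound in (3) comes from a finer estimate. For a matrix $W$ with $\|W\|\le1$, put
$$I_W=\{(a,Wa):|Wa|=|a|\}\subset\C^q\oplus\C^p .$$
This subspace specifies the boundary component containing $W$. Let $f^*(e)=\lim_{t\uparrow1}f(te)$, which exists for almost every $e\in M$.

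\begin{Thm}\label{degree}
Let $\Omega$ be as above and let $f\colon\Omega\to D^I_{p,q}$, $q\le p$, be a proper holomorphic map. Then $e\mapsto I_{f^*(e)}$ agrees almost everywhere with a rational map $\sigma_f\colon\D\dashrightarrow Gr(m,\C^{q+p})$. Its degree $d=\deg\sigma_f^*\mathcal O(1)$ satisfies
\begin{equation}\label{bound}
1\le m\le d,\qquad m+(r-1)\,d\le q .
\end{equation}
For all $r\ge2$ and $1\le m\le d$, and $q=m+(r-1)d$, there are proper maps $D^I_{r,r}\to D^I_{q,q}$ and $D^{III}_r\to D^{III}_q\subset D^I_{q,q}$ with these invariants.
\end{Thm}

For $m=1$, \eqref{bound} is D'Angelo's estimate with ranks in place of dimensions. The range $q<2r-1$ of \cite{KMS23} is exactly the range in which \eqref{bound} forces $d=1$. The next result describes $f$ itself.

\begin{Thm}\label{structure}
Let $f$, $m$, $d$ be as in Theorem~\ref{degree}, and put $n_0=m+(r-1)d$. There are integers $0\le p_0\le p-n_0$ and $0\le q_0\le q-n_0$, and rational matrix functions $R,S,T$ on $V$ of sizes $p\times q$, $p\times p_0$, $q_0\times q$, such that
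$$f=R+S\,h\,T$$
for a meromorphic $p_0\times q_0$ matrix function $h$ on $\Omega$. The degrees of $R,S,T$ are bounded in terms of $\Omega,p,q$. Every holomorphic map $\Omega\to D^I_{p,q}$ of the form $R+Sh'T$, with $h'$ meromorphic, is proper. In particular, $f$ is rational if $m+(r-1)d=q$.
\end{Thm}

The block form of \cite{KMS23} is the special case of this formula in which $R$ is linear and $S,T$ are constant. Constant $S$ and $T$ do not suffice in general: the Appendix gives proper maps, holomorphic across the boundary, which are not rational and do not split. At the critical rank $q=2r-1$, every proper map with $d>1$ is rational; compare \cite[Corollary 1.3]{K23}, where $f$ is assumed smooth up to the boundary.

Our last theorem holds for every target, including reducible and exceptional ones.

\begin{Thm}\label{general}
Let $\Omega$ be irreducible of rank at least two, and let $\Omega'$ be any bounded symmetric domain.
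\begin{enumerate}
\item[(a)] Conditions $(1)$, $(2)$, $(4)$ of Theorem~\ref{main} are equivalent for holomorphic maps $\Omega\to\Omega'$.
\item[(b)] If proper holomorphic maps $\Omega\to\Omega'$ converge locally uniformly to a map with values in $\Omega'$, then the limit is proper. Hence the proper holomorphic maps with $f(0)=0$ form a compact space.
\item[(c)] There is a number $N(\Omega,\Omega')$ such that every fiber of every proper holomorphic map $\Omega\to\Omega'$ has at most $N(\Omega,\Omega')$ points.
\end{enumerate}
\end{Thm}

By (a), a holomorphic map $\Omega\to\Omega'$ which is proper near one boundary point is proper (Remark~\ref{local}), and a proper map into a product has a proper component. All three statements fail for self-maps of the disk, as Blaschke products show.

We note what is not proved. We do not determine which isotropic sections admit a subordinate map, nor whether such a map can always be chosen rational. The sharp inequality \eqref{bound} is for type~I targets. It applies to types II and III through their inclusions in $D^I_{n,n}$, and we give no intrinsic version for exceptional targets.

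The proof has three steps. The first follows \cite{MT92} and \cite{KMS23}: radial limits on boundary components and a Hartogs theorem give a rational moduli map. From it we extract $\sigma_f$, which records only the directions in which $f$ reaches the boundary.

In the second step we restrict $f$ to a Siegel upper half space of rank $r$. The subspaces $\sigma_f(\mu)$, for the $X_\mu$ through a point, span a rational vector bundle. Differentiating its Hermitian form at a general Shilov boundary point gives a positive linear map $\Phi$, and the Schwarz--Pick inequality identifies the kernels of $\Phi$ with $\sigma_f$. The estimate \eqref{bound} then becomes linear algebra. The comparison of successive dimensions in this step is modeled on the indices $i_r$ of \cite{KMS23}. For smooth maps, a positive linear map at a Shilov boundary point is also used in \cite{G26}.

In the third step an isotropic section defines a contact map of $M$, which pulls the contact volume back to a finite measure. If $f$ stayed in a compact set along a divergent sequence, this measure would concentrate on a null set.

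Section~\ref{prelim} fixes notation. Sections~\ref{moduli}, \ref{deg} and \ref{contact} carry out the three steps, and Section~\ref{proofs} assembles the theorems. The examples are in Section~\ref{appendix}.

\section{Preliminaries}\label{prelim}

\subsection{Bounded symmetric domains}
Our references are \cite{L77} and \cite{W72}. From now on $\Omega\subset V$ is irreducible of rank $r\ge2$, with compact dual $X\supset V$. Let $G$ be the identity component of $\Aut(\Omega)$, let $K$ be the stabilizer of $0$, and let $G^\C$ be the complexification of $G$, acting on $X$.

The group $K$ is transitive on $M$. Each $e\in M$ has a Peirce decomposition $V=\C e\oplus V_1(e)\oplus V_0(e)$, and $\|te+w\|=\max(|t|,\|w\|)$ for $w\in V_0(e)$. Put $\Omega_e=\Omega\cap V_0(e)$. The maximal boundary components are the sets $e+\Omega_e$. The group $G$ permutes them transitively, so it acts on $M$, and $M=G/P$ with $P$ parabolic.

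We have $T_eM=i\R e\oplus V_1(e)$. Put $\ell=\dim_\C V_1(e)$. Use the $K$-invariant Hermitian product with $\langle e,e\rangle=1$ to define a one-form on $M$ by $\theta_e(\xi)=\Im\langle\xi,e\rangle$. The manifold $M$ is the unit circle bundle over a complex submanifold of $\PP(V)$, and $d\theta$ is a multiple of the pull-back of the Fubini--Study form. So $\theta$ is a contact form. Let $\vol=c_0|\theta\wedge(d\theta)^\ell|$ be the $K$-invariant probability measure on $M$.

\begin{Lem}\label{contract}
For each $\eps>0$ there is $C_\eps$ such that every $g\in G$ admits a Borel set $U\subset M$ with
$$\vol(U)\ge1-\eps,\qquad \vol(gU)\le C_\eps\,(1-\|g(0)\|).$$
\end{Lem}

\begin{proof}
By the Cartan decomposition, we may assume that $g$ lies in the split torus of a frame $e_1,\dots,e_r$, with $g(0)=\sum\tanh(s_j)e_j$ and $s_1\ge\dots\ge s_r\ge0$. The open Bruhat cell centered at $e_1\in M$ has full measure. In exponential coordinates on it, $g$ is diagonal. Its eigenvalues are among $\exp(-2s_1)$, $\exp(-s_1\pm s_j)$ and $\exp(-s_1)$, and the first one occurs. All are at most $1$, and $\exp(-2s_1)\le1-\tanh s_1=1-\|g(0)\|$. Take for $U$ a coordinate ball of measure at least $1-\eps$. Then $gU\subset U$, and $\vol$ has bounded density on $U$.
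\end{proof}

\subsection{Moduli spaces of characteristic subspaces}\label{css}
For $e\in M$, let $X_e$ be the closure of $e+V_0(e)$ in $X$. Its translates under $G^\C$ are the characteristic subspaces $X_\mu$ of rank $r-1$. They are parametrized by $\D=G^\C/P^\C$, and a nonempty intersection $X_\mu\cap V$ is an affine subspace; see \cite{MT92} and \cite[Section 2]{KMS23}. The manifold $M$ is the set of real points of $\D$ for a conjugation $\mu\mapsto\bar\mu$. In particular it is maximally totally real and Zariski dense. The set $\D(\Omega)=\{\mu:X_\mu\cap\Omega\ne\emptyset\}$ is an open $G$-orbit. We use the following Hartogs theorem, in the form recalled in \cite[Section 2.1]{KMS23}.

\begin{Thm}[Mok--Tsai \cite{MT92}]\label{MT}
Every meromorphic function on $\D(\Omega)$ extends to a rational function on $\D$.
\end{Thm}

A scalar $t\in\C^*$ acts on $\D$, and $t\cdot e$ corresponds to the affine space $te+V_0(e)$. The map $t\mapsto t\cdot e$ extends to a rational curve $C_e\subset\D$, and $\deg L$ means the degree of $L$ on $C_e$. If $\Omega$ is of type~I, then $\D$ is a variety of point--hyperplane flags and $C_e$ has bidegree $(1,1)$. Otherwise $\D$ has Picard number one. In both cases, \emph{only finitely many line bundles of bounded degree have a nonzero section}. For a rational map $\sigma$ from $\D$ to a Grassmannian, $\sigma^*\mathcal O(1)$ denotes the line bundle obtained by extension across the indeterminacy locus, which has codimension at least two.

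The Cayley transform identifies $D^{III}_r$ with $\HH_r=\{Z\in\Sym_r(\C):\Im Z>0\}$. In this model $\D=\PP(\C^r\oplus\C^r)$, $M=\R\PP^{2r-1}$, the curves $C_e$ are lines, and $[x:y]$ corresponds to $\{Z:Zx=y\}$. For real $[x:y]$, the associated boundary component contains all $Z$ such that $Zx=y$ and $\Im Z\ge0$ has rank $r-1$.

Every $\Omega$ of rank $r$ contains a copy of $D^{III}_r$. Indeed, the Peirce $2$-space of a maximal tripotent is the complexification of a simple Euclidean Jordan algebra of rank $r$. By the classification \cite[Chapter V]{FK94}, this algebra contains $\Sym_r(\R)$. We get a linear subdomain $\Omega_0\cong D^{III}_r$ whose minimal tripotents form a subset $M_0\subset M$. The inclusion is equivariant. Thus $M_0\subset M$ complexifies to a morphism $j\colon\PP^{2r-1}\to\D$, which preserves the curves $C_e$ and the relation $z\in X_\mu$.

\subsection{Graphs of contractions}
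On $E=\C^q\oplus\C^p$ consider the Hermitian form
$$[(a,b),(a',b')]=\langle a,a'\rangle-\langle b,b'\rangle .$$
For $\|W\|\le1$, the form is semipositive on the graph $\Gamma_W=\{(a,Wa)\}$, and $I_W$ is the space of null vectors in $\Gamma_W$. Moreover,
\begin{equation}\label{adj}
(a,b)\in I_W\iff |a|=|b|\ \text{ and }\ a=W^*b .
\end{equation}
So $I_W$ is also the space of null vectors orthogonal to $\Gamma_W$.

Let $g$ be a holomorphic matrix function on a connected manifold, with $\|g\|\le1$. The maximum principle, applied to $\langle ga,b\rangle$, shows that $I_{g(w)}$ does not depend on $w$. If $g$ is defined on the upper half plane, the matrix Schwarz--Pick inequality holds:
\begin{equation}\label{pick}
|[v,v']|^2\le\frac{|\zeta-\bar\zeta'|^2}{4\Im\zeta\,\Im\zeta'}\,[v,v]\,[v',v'],
\qquad v\in\Gamma_{g(\zeta)},\ v'\in\Gamma_{g(\zeta')} .
\end{equation}
This is the Cauchy--Schwarz inequality for the positive Pick kernel $i\,(I-g(\zeta')^*g(\zeta))/(\zeta-\bar\zeta')$; see \cite{AM02}.

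\section{Induced moduli map}\label{moduli}

In this section and the next, $f\colon\Omega\to D^I_{p,q}$ is any holomorphic map. We assume neither properness nor $q\le p$. For $\mu\in\D(\Omega)$ put
$$\Lambda(\mu)=\bigcap_{z\in X_\mu\cap\Omega}\Gamma_{f(z)}\subset E .$$

\begin{Lem}\label{sharp}
There is a rational map $f^\sharp\colon\D\dashrightarrow Gr(s,E)$ which agrees with $\Lambda$ outside a proper analytic subset $\Sigma$ of $\D(\Omega)$. At every $\mu\in\D(\Omega)$ where $f^\sharp$ is holomorphic, $f^\sharp(\mu)\subset\Lambda(\mu)$.
\end{Lem}

\begin{proof}
Near $\mu_0\in\D(\Omega)$, write $X_\mu=\gamma(\mu)X_{\mu_0}$, where $\gamma$ is a holomorphic map into $G^\C$ with $\gamma(\mu_0)=1$. Take a nonempty open set $B\Subset X_{\mu_0}\cap\Omega$. The set $X_\mu\cap\Omega$ is convex. So, by the identity theorem, $\Lambda(\mu)$ is the common kernel of the maps $(a,b)\mapsto f(\gamma(\mu)z)a-b$, $z\in B$. These maps depend holomorphically on $\mu$. Hence $\Lambda$ has its minimal dimension $s$ outside a proper analytic subset, and there its Pl\"ucker coordinates are given by minors. It therefore defines a meromorphic map on the connected manifold $\D(\Omega)$. Apply Theorem~\ref{MT} to the ratios of its Pl\"ucker coordinates. The last assertion follows by continuity.
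\end{proof}

Fix $e\in M$. Apply Fatou's theorem to $t\mapsto f(te+w)$ for $w$ in a countable dense subset of $\Omega_e$, and then use Montel's theorem and Fubini's theorem. It follows that for almost every $e$ the limit
\begin{equation}\label{radial}
f^*(e+w)=\lim_{t\uparrow1}f(te+w)
\end{equation}
exists locally uniformly in $w\in\Omega_e$. It is holomorphic in $w$, so $I_{f^*(e+w)}=I_{f^*(e)}$.

\begin{Lem}\label{sigma}
There are $m\ge0$ and a rational map $\sigma_f\colon\D\dashrightarrow Gr(m,E)$ such that $\sigma_f(e)=I_{f^*(e)}$ for almost every $e\in M$. If $\sigma_f$ is holomorphic at $\mu$ and $z\in X_\mu\cap\Omega$, then $\sigma_f(\mu)\subset\Gamma_{f(z)}$. For $g\in G$ we have $\sigma_{f\circ g}=\sigma_f\circ g$.
\end{Lem}

\begin{proof}
When \eqref{radial} exists, put $\Lambda^*(e)=\bigcap_{w\in\Omega_e}\Gamma_{f^*(e+w)}$. We claim that $\Lambda^*(e)=f^\sharp(e)$ almost everywhere. Letting $t\uparrow1$ in $f^\sharp(t\cdot e)\subset\Gamma_{f(te+w)}$ gives $f^\sharp(e)\subset\Lambda^*(e)$. So it suffices to show $\dim\Lambda^*(e)\le s$ almost everywhere.

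The submanifold $\frac12\cdot M\subset\D(\Omega)$ is maximally totally real, so it meets $\Sigma$ in a null set. Fix $e$ with $\frac12\cdot e\notin\Sigma$. There are finitely many $w_i\in\Omega_e$ such that the matrix $\Theta(t)$ obtained by stacking the differences $f(te+w_i)-f(te)$ has rank $q-s$ at $t=\frac12$. Some minor of $\Theta$ of order $q-s$ is then a nonzero bounded holomorphic function on the disk. Its radial limits are nonzero almost everywhere. Hence $\dim\Lambda^*(te)\le s$ for almost every $|t|=1$, and Fubini's theorem proves the claim.

We have $I_{f^*(e)}\subset\Lambda^*(e)\subset\Gamma_{f^*(e)}$. Thus, for almost every $e$, the space $I_{f^*(e)}$ is the radical of $[\ ,\ ]$ on $f^\sharp(e)$. Take a rational frame $v_1,\dots,v_s$ of $f^\sharp$. The matrix $([v_i(\mu),v_k(\bar\mu)])$ is rational in $\mu$ and restricts on $M$ to the Gram matrix. Its kernel defines a rational family $\sigma_f\subset f^\sharp$ of generic dimension $m$, which has the first property. The inclusion $\sigma_f(\mu)\subset\Gamma_{f(z)}$ follows from Lemma~\ref{sharp} and continuity. Finally, $(f\circ g)^\sharp=f^\sharp\circ g$, and $g$ commutes with conjugation.
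\end{proof}

We call $e\in M$ \emph{regular} for $f$ if \eqref{radial} exists, $\sigma_f$ is holomorphic at $e$, and $\sigma_f(e)=I_{f^*(e)}$. Almost every point is regular. Since $I_W\ne0$ exactly when $\|W\|=1$,
\begin{equation}\label{mpos}
m\ge1\iff f\text{ satisfies condition (2) of Theorem~\ref{main}} .
\end{equation}

\section{Degree of the induced moduli map}\label{deg}

Suppose that $m\ge1$, and put $d=\deg\sigma_f^*\mathcal O(1)$. For $z\in V$, let $\V(z)$ be the span of all $\sigma_f(\mu)$ such that $z\in X_\mu$ and $\sigma_f$ is holomorphic at $\mu$. Its dimension is maximal on a Zariski open set, and there $\V$ is a holomorphic subbundle of the trivial bundle with fiber $E$. By Lemma~\ref{sigma},
\begin{equation}\label{Vgraph}
\V(z)\subset\Gamma_{f(z)},\qquad z\in\Omega .
\end{equation}

\begin{Pro}\label{key}
We have $m\le d$, and the generic dimension of $\V$ is at least $m+(r-1)d$.
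\end{Pro}

We first prove the statement in linear algebra to which this reduces.

\begin{Lem}\label{linear}
Let $\Phi$ be a linear map from $\Sym_r(\R)$ to the Hermitian forms on $\C^n$, with $\Phi(Y)>0$ for $Y>0$. Let $\tau\colon\PP^{r-1}\dashrightarrow Gr(m,\C^n)$ be a rational map of degree $d$, with $m\ge1$. Suppose that for almost every $x\in\R\PP^{r-1}$,
$$\ker\Phi(Y)=\tau(x)\quad\text{whenever }Y\ge0\text{ and }\ker Y=\R x .$$
Then $m\le d$ and $n\ge m+(r-1)d$.
\end{Lem}

\begin{proof}
For a subspace $S\subset\R^r$ put $N(S)=\bigcap_{u\in S}\ker\Phi(uu^t)$. By positivity, $N(S)=\ker\Phi(Y)$ for every $Y\ge0$ with range $S$. Consequently
$$N(S_1+S_2)=N(S_1)\cap N(S_2),\qquad N(S_1\cap S_2)\supset N(S_1)+N(S_2).$$
Let $n_i$ be the generic dimension of $N(S)$ for $S$ of codimension $i$. Then $n_0=0$, $n_1=m$ and $n_r=n$. For $1\le i\le r-1$, choose $S_1,S_2$ of codimension $i$ whose sum has codimension $i-1$. A general such pair has $S_1$, $S_2$, $S_1+S_2$ and $S_1\cap S_2$ all generic. The two relations give $n_{i+1}\ge2n_i-n_{i-1}$. Therefore
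\begin{equation}\label{convex}
n\ge m+(r-1)\rho,\qquad\rho:=n_2-m .
\end{equation}

It remains to show $m\le d\le\rho$. Take a general $S$ of codimension two. For $u\in S^\perp$, let $B(u)$ be the matrix of the restriction of $\Phi(uu^t)$ to $N(S)$. Its entries are quadratic forms in two variables, which we extend to complex $u$. For real $u\neq0$ we have $\ker B(u)=N(S+\R u)$. For almost every such $u$ this equals $\tau(x)$, where $x\in S^\perp$ is obtained from $u$ by a rotation through a right angle. Since $\PP(S^\perp)$ is a general line, the kernels of $B$ define a subbundle $\mathcal N\subset N(S)\otimes\mathcal O_{\PP^1}$ of rank $m$ and degree $-d$.

Write $\mathcal N=\bigoplus\mathcal O(-d_i)$ with $d_i\ge0$. A summand with $d_i=0$ would give a nonzero vector of $N(S)\cap N(S^\perp)=N(\R^r)=0$. Hence all $d_i\ge1$, so $d\ge m$ and $\rho\ge1$.

The generic rank of $B$ is $\rho$. So $\bigwedge^\rho B$ has generic rank one, and its entries are homogeneous of degree $2\rho$. Write
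$$\textstyle\bigwedge^\rho B(u)=\varphi(u)\,\alpha(u)\,\beta(u)^t ,$$
where $\varphi$ is a scalar form and $\alpha,\beta$ are vectors of forms without common zeros. Then $\beta$ is the Pl\"ucker vector of the annihilator of $\mathcal N$, so $\deg\beta=d$. The vector $\alpha$ is the Pl\"ucker vector of the image of $B(u)$. Since $B(u)=B(\bar u)^*$, this image is the orthogonal complement of $\ker B(\bar u)$, so $\deg\alpha=d$ too. Thus $2d\le2\rho$, and \eqref{convex} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
\emph{Step 1: reduction to $\HH_r$.}
Let $\Omega_0$, $M_0$ and $j$ be as in Section~\ref{css}. By Kleiman's transversality theorem \cite{Kl74}, there is a Zariski open set of $\gamma\in G^\C$ for which the preimage under $\gamma\circ j$ of the indeterminacy locus of $\sigma_f$ has codimension at least two. Choose $g\in G$ in this set. For almost every $k\in K$, the element $gk$ is also in the set. By Fubini's theorem, for almost every $k$, almost every point of $kM_0$ is regular for $f\circ g$. Fix $k$ with both properties, and put $f_0=(f\circ gk)|_{\Omega_0}$.

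Comparing radial limits on $M_0$ gives $\sigma_{f_0}=\sigma_f\circ gk\circ j$. Hence $f_0$ has the same $m$ and $d$ as $f$. At a general $z\in\Omega_0$, the space $\V$ of $f_0$ is contained in the space $\V$ of $f$ at $gk(z)$. So we may assume $\Omega=\HH_r$. Write $\sigma=\sigma_f$, and let $n$ be the generic dimension of $\V$.

\emph{Step 2: a general Shilov boundary point.}
The map $(Z,[x])\mapsto[x:Zx]$ is a submersion, both over $\C$ and over $\R$. We can therefore choose $Z_0\in\Sym_r(\R)$ such that:
\begin{enumerate}
\item[(i)] $\V$ is a holomorphic subbundle of rank $n$ near $Z_0$;
\item[(ii)] the subspace $\{[x:Z_0x]\}\cong\PP^{r-1}$ meets the indeterminacy locus of $\sigma$ in codimension at least two;
\item[(iii)] $[x:Z_0x]$ is regular for almost every real $x$.
\end{enumerate}
Choose a holomorphic frame $\mathbf s(Z)\colon\C^n\to\V(Z)$ near $Z_0$, and let $H(Z)$ be its Gram matrix for $[\ ,\ ]$. By \eqref{Vgraph} and continuity, $H(Z)\ge0$ when $\Im Z\ge0$.

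If $Z$ is real, then $\V(Z)$ is spanned by the spaces $\sigma([x:Zx])$ with $x$ real, because real points are Zariski dense. These spaces consist of null vectors. A semipositive form on a space spanned by null vectors is zero, so $H(Z)=0$ for real $Z$. Define
$$\Phi(Y)=\frac{d}{d\eps}\Big|_{\eps=0}H(Z_0+i\eps Y),\qquad Y\in\Sym_r(\R).$$
This is linear in $Y$, and $\Phi(Y)\ge0$ for $Y\ge0$.

\emph{Step 3: the kernels of $\Phi$.}
Suppose that either $Y>0$, or $Y\ge0$ has kernel $\R x$ with $\mu=[x:Z_0x]$ regular. For $\Im\zeta>0$, put $g(\zeta)=f(Z_0+\zeta Y)$ in the first case and $g(\zeta)=f^*(Z_0+\zeta Y)$ in the second. In the second case $Z_0+\zeta Y$ lies in the boundary component of $\mu$. In both cases $g$ is holomorphic and $\|g\|\le1$. By \eqref{Vgraph}, passing to the limit \eqref{radial} in the second case,
$$\V(Z_0+i\eps Y)\subset\Gamma_{g(i\eps)}\qquad\text{for small }\eps>0 .$$

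Let $c\in\ker\Phi(Y)$ and $v_\eps=\mathbf s(Z_0+i\eps Y)c$. Then $[v_\eps,v_\eps]=O(\eps^2)$. For $v\in\Gamma_{g(i)}$, inequality \eqref{pick} gives $|[v,v_\eps]|^2=O(\eps)$. Thus the null vector $v_0$ is orthogonal to $\Gamma_{g(i)}$, and $v_0\in I_{g(i)}$ by \eqref{adj}. In the first case $I_{g(i)}=0$, so $\Phi(Y)>0$. In the second case we obtain $\mathbf s(Z_0)\ker\Phi(Y)\subset\sigma(\mu)$.

Conversely, in the second case let $v\in\sigma(\mu)$. Since $(Z_0+i\eps Y)x=Z_0x$, we can write $v=\mathbf s(Z_0+i\eps Y)c(\eps)$ with $c(\eps)$ smooth. Then
$$0=[v,v]=\eps\,c(0)^*\Phi(Y)c(0)+O(\eps^2),$$
so $c(0)\in\ker\Phi(Y)$.

Thus Lemma~\ref{linear} applies to $\tau(x)=\mathbf s(Z_0)^{-1}\sigma([x:Z_0x])$, which has degree $d$ by (ii).
\end{proof}

\section{Contact volume of an isotropic section}\label{contact}

Let $M'$ be the manifold of $p\times q$ partial isometries of rank one, with the one-form $\theta'_{e'}(\eta)=\Im\operatorname{tr}(\eta e'^*)$. An isotropic section $F=(a,b)$ of $L$ defines a real rational map and a measure on $M$:
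$$\psi_F=\frac{ba^*}{|a|^2}\colon M\setminus\{F=0\}\to M',\qquad
\nu_F=c_0\,\big|\psi_F^*\big(\theta'\wedge(d\theta')^\ell\big)\big| .$$
The null set $\{F=0\}$ is given mass zero.

\begin{Lem}\label{upper}
The mass $\nu_F(M)$ is bounded in terms of $L,p,q$. There are also $C,\alpha>0$, depending on $F$, with $\nu_F(U)\le C\vol(U)^\alpha$ for all Borel sets $U\subset M$.
\end{Lem}

\begin{proof}
The mass is at most a constant times the $(2\ell+1)$-dimensional volume of the graph of $\psi_F$ in the compact manifold $M\times M'$. As $F$ varies, these graphs are fibers of one semialgebraic family. Their volumes are therefore bounded, by the Cauchy--Crofton formula \cite[Chapter 5]{YC04}.

By Hironaka's theorem \cite{H64}, there is a composition of real blow-ups $\pi\colon\widetilde M\to M$, with $\widetilde M$ compact and smooth, such that $\psi_F\circ\pi$ extends real analytically to $\widetilde M$. So $\pi^*\nu_F$ has bounded density. The Jacobian $\mathcal J$ of $\pi$ is locally the modulus of a nonzero real analytic function. Hence $\mathcal J^{-\eta}$ is integrable for some $\eta>0$. H\"older's inequality gives
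$$\nu_F(U)\le C\int_{\pi^{-1}U}1\le C\Big(\int_{\pi^{-1}U}\mathcal J\Big)^{\frac\eta{1+\eta}}\Big(\int_{\widetilde M}\mathcal J^{-\eta}\Big)^{\frac1{1+\eta}},$$
and the first integral on the right is $\vol(U)$.
\end{proof}

\begin{Lem}\label{lower}
If $f$ is subordinate to $F$, then for all $g\in G$ and all Borel sets $U\subset M$,
$$\nu_F(gU)\ge\Big(\frac{1-\|f(g(0))\|}4\Big)^{\ell+1}\vol(U).$$
\end{Lem}

\begin{proof}
The map $f\circ g$ is subordinate to $g^*F$, and $\nu_{g^*F}(U)=\nu_F(gU)$. So we may assume $g=1$. It suffices to prove
\begin{equation}\label{lambda}
\psi_F^*\theta'=\lambda\theta\quad\text{with}\quad\lambda\ge\tfrac14(1-\|f(0)\|),
\end{equation}
because then $\nu_F=\lambda^{\ell+1}\vol$.

Fix $e\in M$ with $F(e)\ne0$, and trivialize $L$ near $e$. The function $u=|a|^2-|b|^2$ vanishes on $M$, and $u\ge0$ on $\D(\Omega)$ by \eqref{sub}. Let $J$ be the complex structure of $\D$. Since $F$ is holomorphic, for $\xi\in T_eM$ we have
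\begin{equation}\label{du}
du(J\xi)=2\Im\big(b^*\partial_\xi b-a^*\partial_\xi a\big)=2|a|^2\,(\psi_F^*\theta')(\xi).
\end{equation}

Let $\xi\in\ker\theta_e=V_1(e)$. Choose $A$ in the Lie algebra of $K$ with $Ae=\xi$, and put $\gamma_\eps=\exp(i\eps A)\in K^\C$. In $V$ we have $\gamma_\eps e=e+i\eps\xi+O(\eps^2)$. The vector $i\xi\in V_1(e)$ is again tangent to $M\subset V$. Hence $\|\gamma_\eps e\|\le1+C\eps^2$ for some $C>0$, and $(1-2C\eps^2)\gamma_\eps e\in\Omega$ for small real $\eps\ne0$.

Now let the same group elements act on $\D$. The curve $\mu_\eps=(1-2C\eps^2)\gamma_\eps\cdot e$ lies in $\D(\Omega)$ for small $\eps\ne0$ of either sign, and its tangent at $\eps=0$ is $J\xi$. So $u(\mu_\eps)$ has a minimum at $\eps=0$. By \eqref{du}, $(\psi_F^*\theta')(\xi)=0$. This proves $\psi_F^*\theta'=\lambda\theta$.

Next take $\xi=ie$, for which $\theta(\xi)=1$. The curve $\exp(-\eps)\cdot e$ in $\D$ has tangent $J\xi$. By \eqref{sub} and the Schwarz lemma, for $t<1$ close to $1$,
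$$\frac{u(t\cdot e)}{|a(t\cdot e)|^2}\ge1-\|f(te)\|\ge\tfrac12(1-t)(1-\|f(0)\|).$$
Divide by $1-t$ and let $t\uparrow1$. By \eqref{du}, $2\lambda(e)\ge\frac12(1-\|f(0)\|)$, which is \eqref{lambda}.
\end{proof}

\section{Proof of Theorems}\label{proofs}

\subsection{Proof of Theorem~\ref{degree}}
Suppose only that $f$ satisfies condition (2) of Theorem~\ref{main}, as every proper map does. By Lemma~\ref{sigma} and \eqref{mpos}, $\sigma_f$ exists and $m\ge1$. Proposition~\ref{key} and \eqref{Vgraph} give $m\le d$ and $m+(r-1)d\le\dim\Gamma_{f(z)}=q$. The extremal examples are in Section~\ref{whitney}. \qed

\subsection{Proof of Theorem~\ref{main}}
The implications $(4)\Rightarrow(1)\Rightarrow(2)$ are clear.

Assume (2), and let $L=\sigma_f^*\mathcal O(1)$. We have just seen that $\deg L=d\le(q-1)/(r-1)$. The Pl\"ucker coordinates of $\sigma_f$ form a section of $L\otimes\bigwedge^mE$. Contracting it with a basis of $\bigwedge^{m-1}E^*$ gives sections $F_i$ of $L\otimes E$. Their values span $\sigma_f(\mu)$ wherever $\sigma_f$ is holomorphic, and they vanish elsewhere. By Lemma~\ref{sigma}, each nonzero $F_i$ is isotropic and $f$ is subordinate to it. This proves (3).

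Assume that $f$ is subordinate to an isotropic section $F$. Given $z\in\Omega$, write $z=g(0)$ and take $U$ from Lemma~\ref{contract} with $\eps=\frac12$. Lemmas~\ref{lower} and \ref{upper} give
$$\frac12\Big(\frac{1-\|f(z)\|}4\Big)^{\ell+1}\le\nu_F(gU)\le C\vol(gU)^\alpha\le C'(1-\|z\|)^\alpha .$$
This is (4), with $\kappa=\alpha/(\ell+1)$. \qed

\subsection{Proof of Theorem~\ref{structure}}
Keep $L$ and $F_i$ from the preceding proof. The characteristic subspaces through $z\in V$ are the translates by $z$ of those through $0$. Translations form a unipotent subgroup of $G^\C$. They act on the finite-dimensional space $H^0(\D,L)$ by matrices which are polynomial in $z$. Translate each $F_i$ by $-z$ and evaluate it at the points $\mu$ with $0\in X_\mu$. This gives a family of $E$-valued polynomials in $z$ whose values span $\V(z)$. Their degrees are bounded in terms of $L$, which belongs to a finite set depending only on $\Omega$ and $q$.

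Choose from this family a basis of its span over the field $\C(V)$. Write the basis as the columns of $\binom AB$, where $A$ is $q\times n$ and $B$ is $p\times n$. By Proposition~\ref{key}, $n\ge n_0$. By \eqref{Vgraph}, $fA=B$, so $A$ has rank $n$.

Apply the same construction to the transposed map $f^t\colon\Omega\to D^I_{q,p}$. By \eqref{adj}, $\sigma_{f^t}(\mu)=\{(\bar b,\bar a):(a,b)\in\sigma_f(\bar\mu)\}$. So $f^t$ has the same $m$ and $d$. After transposing back, we get polynomial matrices $A',B'$ with $A'f=B'$, where $A'$ is $n'\times p$ of rank $n'\ge n_0$.

The linear system
$$WA=B,\qquad A'W=B'$$
has coefficients in $\C(V)$, and it has the solution $f$ over the field of meromorphic functions on $\Omega$. Hence it has a solution $R$ over $\C(V)$. Let the $q_0=q-n$ rows of $T$ be a basis of the left kernel of $A$. Let the $p_0=p-n'$ columns of $S$ be a basis of the kernel of $A'$. The meromorphic solutions of the system are then exactly the matrices $R+Sh'T$. By Cramer's rule, $R,S,T$ can be chosen of bounded degree.

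If $g=R+Sh'T$ is a holomorphic map into $D^I_{p,q}$, then $gA=B$. So $\V(z)\subset\Gamma_{g(z)}$ for general $z$, and by continuity $g$ is subordinate to every nonzero $F_i$. It is proper by Theorem~\ref{main}. Finally, $n_0=q$ forces $q_0=0$ and $f=R$. \qed

\subsection{Proof of Theorem~\ref{general}}
Let $V'$ be the Jordan triple of $\Omega'$. Its quadratic representation $Q(w)\colon\overline{V'}\to V'$ is a holomorphic quadratic polynomial in $w$. The joint Peirce decomposition \cite[\S3]{L77} shows that its operator norm for the trace inner product is $\|w\|^2$. Replacing $f$ by $Q\circ f$, we may assume in all three parts that $\Omega'=D^I_{p,q}$. Then (a) is part of Theorem~\ref{main}.

(b) Let $f_i\to f$, and let $f_i$ be subordinate to $F_i$ as in Theorem~\ref{main}(3). Only finitely many line bundles occur. After passing to a subsequence, the $F_i$ are sections of one bundle. After scaling them to unit norm and passing to a further subsequence, they converge to some $F\ne0$. Then $F$ is isotropic and $f$ is subordinate to it, so $f$ is proper. Compactness follows from Montel's theorem, since a limit with $f(0)=0$ takes values in $\Omega'$.

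(c) Composing with an automorphism of the target, we need only consider the fiber over $0$. By Theorem~\ref{main}(3) and Lemma~\ref{upper}, each proper $f$ is subordinate to some $F$ with $\nu_F(M)\le A_0$, where $A_0$ is independent of $f$. Put $c=4^{-\ell-1}$, choose an integer $N_0>2A_0/c$, and put $\eps=1/(2N_0)$. Choose $\rho_0$ so that $C_\eps(1-\|z\|)\le\eps$ whenever the Kobayashi distance from $0$ to $z$ exceeds $\rho_0$.

Suppose that $f^{-1}(0)$ contains points $g_1(0),\dots,g_{N_0}(0)$, with $g_i\in G$, at mutual distances greater than $\rho_0$. Put $\vol_i=(g_i)_*\vol$. Lemma~\ref{lower} gives $\nu_F\ge c\vol_i$. For $i<k$, Lemma~\ref{contract} applied to $g_i^{-1}g_k$ gives a set $U_{ik}$ with $\vol_k(U_{ik})\ge1-\eps$ and $\vol_i(U_{ik})\le\eps$. The sets
$$U_k=\bigcap_{i<k}U_{ik}\setminus\bigcup_{l>k}U_{kl}$$
are disjoint, and $\vol_k(U_k)\ge\frac12$. Thus $\nu_F(M)\ge cN_0/2>A_0$, a contradiction. So every fiber is covered by $N_0$ closed balls of radius $\rho_0$ centered at points of the fiber.

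If (c) failed, there would be proper maps $f_i$ with $f_i(0)=0$ and with at least $i$ zeros in the closed ball of radius $\rho_0$ about $0$. By (b), a subsequence converges to a proper map $f$. The zero set of $f$ is compact and analytic, hence finite. At each zero of $f$, a general linear map $\varpi$ from the target to $V$ makes $\varpi\circ f$ have an isolated zero. Rouch\'e's theorem bounds the number of nearby zeros of $\varpi\circ f_i$, and hence of $f_i$, for large $i$. In the rest of the ball, $f_i$ has no zeros for large $i$. This is a contradiction. \qed

\begin{Rem}\label{local}
Suppose that $\|f(z)\|\to1$ as $z\to\partial\Omega$ inside some open set which meets $\partial\Omega$. The maximal boundary components are dense in $\partial\Omega$. So for all $e$ in a nonempty open subset of $M$ there is $w\in\Omega_e$ with $\|f(te+w)\|\to1$ as $t\uparrow1$. The Kobayashi distance between $te$ and $te+w$ stays bounded, so $\|f(te)\|\to1$. By Theorem~\ref{general}(a), $f$ is proper.
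\end{Rem}

\section{Appendix}\label{appendix}

\subsection{Extremal maps}\label{whitney}
These maps are variants of the generalized Whitney maps of \cite{S15}. Realize $D^I_{n,n}$ as the set of $n\times n$ matrices with $\Im Z=(Z-Z^*)/2i>0$. In this realization the space $I_W$ corresponds to the graph of $W$ over $\ker\Im W$. Let $q=1+(r-1)d$. For $0\le i\le d-1$, let $\Pi_i\colon\C^q\to\C^r$ select the coordinates $i(r-1)+1,\dots,i(r-1)+r$. Put
$$f(Z)=\sum_{i=0}^{d-1}\Pi_i^t\,Z\,\Pi_i .$$
Then $\Im f(Z)=f(\Im Z)$, so $f$ maps $D^I_{r,r}$ into $D^I_{q,q}$. It also maps $\HH_r$ into $\HH_q$.

Suppose that $\Im Z\ge0$ has kernel $\C x$, with $x_1x_r\ne0$. The kernel of $\Im f(Z)$ consists of the vectors $a$ with $\Pi_ia\in\C x$ for all $i$. Consecutive blocks share one coordinate, so this kernel is the line spanned by the vector $a(x)$ defined by
$$\Pi_i\,a(x)=x_1^{d-1-i}x_r^i\,x .$$
By Theorem~\ref{main}(2), $f$ is proper, and $m=1$. If $Zx=y$, then
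$$f(Z)a(x)=b(x,y):=\sum_ix_1^{d-1-i}x_r^i\,\Pi_i^ty .$$
Thus $\sigma_f=[a(x):b(x,y)]$. Its components are homogeneous of degree $d$ and include $x_1^d$ and $x_r^d$, so they have no common factor. The curves $C_e$ are lines in the variables $[x:y]$. So $\sigma_f$ has degree $d$, for both source domains.

Any isotropic section to which $f$ is subordinate takes values in $\sigma_f$ on $M$, and is therefore a multiple of $(a,b)$. Hence the bound in Theorem~\ref{main}(3) is attained.

The invariants $m$ and $d$ are additive under block sums. For general $1\le m\le d$, take the block sum of the above map of degree $d-m+1$ and $m-1$ copies of the identity. The target has rank $m+(r-1)d$.

\subsection{Proper maps which do not split}
Let $P_+$ and $P_-$ be the orthogonal projections of $\C^r\otimes\C^r$ onto the symmetric and the skew-symmetric tensors. Let $h$ be a non-rational entire function of $Z$ with $|h|\le\frac12$ on $D^I_{r,r}$, in the bounded realization. Put
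$$f(Z)=\big(P_++h(Z)P_-\big)(Z\otimes I_r).$$
Then $\|f(Z)\|=\|Z\|$, so $f\colon D^I_{r,r}\to D^I_{r^2,r^2}$ is proper, and it is not rational. For $e=vu^*$ with unit vectors $u,v$, the space $\sigma_f(e)$ is the line spanned by $(u\otimes v,\,v\otimes v)$. These lines span $(\C^r\otimes\C^r)\oplus S^2\C^r$, whose orthogonal complement in $E$ is the negative definite space $0\oplus\bigwedge^2\C^r$.

Suppose that $f$ is block diagonal up to automorphisms. Then there is an orthogonal decomposition $E=E_1\oplus E_2$ which splits every $\Gamma_{f(Z)}$, and hence every $\sigma_f(e)$. Each line $\sigma_f(e)$ lies in one of the summands. By connectedness they all lie in the same one, say $E_1$. So $E_2\subset0\oplus\bigwedge^2\C^r$. This space has no positive vectors, so $\Gamma_{f(Z)}\subset E_1$ for all $Z$. Since $f(Z)$ is invertible for general $Z$, we get $E_2=0$. Thus $f$ has no rational block, and the decompositions of \cite{KMS23} and \cite{K23} do not extend to all proper maps.

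\end{document}
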